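\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{exam}{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\one}{\mathbf 1}
\newcommand{\x}{\boldsymbol x}
\newcommand{\y}{\boldsymbol y}
\newcommand{\z}{\boldsymbol z}
\newcommand{\w}{\boldsymbol w}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\Cex}{C_{\mathrm{ex}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On the Optimality of Lattice Partitions for\\ Physical-Layer Network Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
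\maketitle

\begin{abstract}
The problem of computing a linear combination of messages over a Gaussian
multiple-access channel is considered. Feng, Silva and Kschischang found a class
of lattice partitions that can be used for this task. We prove that this class is
optimal among all codes, for any number of users and any channel gains, provided
that every received signal-to-noise ratio is at least $29$. This determines the
computation capacity. For $L$ users with a common signal-to-noise ratio $P$ it is
the Nazer--Gastpar rate $\log(1/L+P)$, and for two users $P\ge7$ suffices. The
converse rests on a new information inequality. We then apply the inequality to
the two-phase Gaussian two-way relay channel with an arbitrary relay. Its exchange
capacity is $\log(1/2+P)+O(P^{-2})$, and the cut-set bound $\log(1+P)$ is not
attained at any $P$. Finally, we show that at low signal-to-noise ratio, time
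sharing between lattice decoding and joint decoding is not optimal.
\end{abstract}

\section{Introduction}

In physical-layer network coding (PNC) \cite{ZLL06}, a relay decodes a function of
several messages from the superposition of their signals. Nazer and Gastpar
\cite{NG11} showed how to decode linear functions with nested lattice codes. Feng,
Silva and Kschischang \cite{FSK10} then asked which lattice partitions suit PNC.
Their main theorem gives a condition under which a partition is a vector space over
a finite field, and can therefore serve as a PNC code.

Their theorem leaves a further question: {\em Can any other code do better?} For two
users with a common signal-to-noise ratio (SNR) $P$, lattices achieve
$\log(1/2+P)$ per complex dimension \cite{WNPS10,NG11}, while the cut-set bound is
$\log(1+P)$. To our knowledge, neither bound has been improved at high SNR.

We answer this question when every received SNR is at least $29$ ($14.7$~dB), a
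threshold that does not depend on the number of users. For two users of equal
strength, $7$ ($8.5$~dB) is enough. First, we prove that no code, with or without
algebraic structure, exceeds the Nazer--Gastpar rate with optimal power control.
Second, we show that this rate is reached by partitions with any annihilator
allowed in \cite{FSK10}, unless such partitions simply have too few cosets. In
particular, the field need not grow with the block length.

The converse is the main contribution, and its idea is as follows. Change the
channel $\x_1+\x_2+\z$ to $(1-\epsilon)\x_1+(1+\epsilon)\x_2+\z$. The cut-set bound
of the first user drops at first order in $\epsilon$. For the receiver, however,
$\epsilon(\x_2-\x_1)$ should act as extra noise, whose power is of second order.
Making this precise produces error terms that measure how far the codebooks are from
Gaussian. We run the argument at two noise levels, chosen so that the errors at each
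level are paid for by the slack at the other.

As an application, we bound the exchange capacity of the two-way relay channel of
Wilson {\em et al.} \cite{WNPS10}, without assuming that the relay decodes anything.
We show that it equals $\log(1/2+P)+O(P^{-2})$ and is below $\log(1+P)$ for every
$P>0$. This disproves the conjecture that $\log(1+P)$ is achievable, which
\cite{WNPS10} attributes to \cite{PY07}.

Some lower limit on the SNR is necessary, and we do not determine the capacity below
our thresholds. We do show that the natural candidate for the whole range is
incorrect.

\section{Physical-Layer Network Coding}

\subsection{Problem Formulation}

There are $L\ge2$ users with independent, uniform messages $\w_\ell\in\FF_q^k$. User
$\ell$ sends $\x_\ell=\mathcal E_\ell(\w_\ell)\in\CC^n$, where
$\|\x_\ell\|^2\le nP$. From
\[
\y=\sum_{\ell=1}^L h_\ell\x_\ell+\z,\qquad \z\sim\CN(0,I_n),
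\]
the receiver estimates $\bu=\sum_\ell a_\ell\w_\ell$. The gains $h_\ell\in\CC$ and
the coefficients $a_\ell\in\FF_q$ are nonzero. Logarithms are natural, and the rate
is $R=(k\log q)/n$.

The {\em computation capacity} $C$ is the supremum of the rates at which the error
probability can be made to vanish as $n\to\infty$. The field may vary with $n$; when
it is fixed we write $C_q$. We let the encoders differ and depend on the gains. Our
converse therefore also covers the model of \cite{FSK10}, where they do not. Our
codes use the gains only through one complex scalar per user, and no such scalar is
needed when the gains are equal.

Put $g_\ell=|h_\ell|\sqrt P$, $g_{\min}=\min_\ell g_\ell$, and
\begin{equation}\label{eq:D}
D=\min_{t\ge0}\Big\{t^2+\sum_{\ell=1}^L(1-tg_\ell)_+^2\Big\}.
\end{equation}
This is the mean squared error of uncoded over-the-air summation under optimal power
control \cite{CZXH19}.

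\subsection{Lattice Partitions and Known Rates}

Let $\OO=\ZZ[\omega]$ be a principal ideal domain that forms a lattice in $\CC$, such
as $\ZZ[i]$. Theorem~2 of \cite{FSK10} says that a partition $\Lambda/\Lambda'$ of
$\OO$-lattices is a vector space over $\FF_q$ if its annihilator is $(\pi)$, where
\begin{equation}\label{eq:ann}
\pi=\pi_1\cdots\pi_s,\qquad (\pi_1),\dots,(\pi_s)\ \text{distinct prime ideals of index } q.
\end{equation}
The theory was later extended to general modules \cite{FSK13}. Asymptotically good
partitions were obtained over the Eisenstein integers \cite{THBN15} and over other
rings of algebraic integers \cite{HNW15}.

With a growing field, the rate $\log(1/D)$ follows from \cite{NG11} by scaling the
inputs. Unequal rates were treated by Nam, Chung and Lee \cite{NCL10} and by Zhu and
Gastpar \cite{ZG17}. Lim {\em et al.} \cite{LFPNG16} obtained rates for general input
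distributions, which improve on the Gaussian formulas near $1.8$~dB. These are
achievability results. The only converse for arbitrary codes that we know is the
cut-set bound $C\le\log(1+g_{\min}^2)$.

\section{The Computation Capacity}

This section proves our main result.

\begin{thm}\label{thm:main}
Suppose that $g_{\min}^2\ge29$, or that $L=2$ and $g_1^2=g_2^2\ge7$. Then
\[
C=\log(1/D).
\]
Moreover, for every $\pi$ satisfying \eqref{eq:ann}, the supremum of the rates
achievable by lattice partitions with annihilator $(\pi)$ is $\min\{C,\,s\log q\}$.
\end{thm}

\begin{exam}
If all $h_\ell=1$, then $D=L/(1+LP)$ and $C=\log(1/L+P)$, so the scheme of
\cite{NG11} is optimal as it stands. In general, order the gains so that
$g_1\le g_2\le\cdots$. Then $\log(1/D)$ meets the cut-set bound if
$g_2\ge g_1+1/g_1$, and is strictly smaller otherwise.
\end{exam}

\subsection{Preliminaries}

Let $X_1,\dots,X_L$ be independent random row vectors in $\CC^n$, each taking
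finitely many values, with $\EE\|X_\ell\|^2\le np_\ell$. We subtract their means,
which changes no mutual information. Let $X$ be the matrix with these rows, let
$X_{-\ell}$ be $X$ without row $\ell$, and put $\Pi=\diag(p_1,\dots,p_L)$. For a
random matrix $A$ with $n$ columns, write
$\langle A\rangle=\frac1n\operatorname{Re}\EE[AA^\dagger]$. We denote the unit
vectors of $\RR^L$ by $e_\ell$ and their sum by $\one$, and put
$Q=I-\one\one^T/L$. Monotonicity refers to the positive semidefinite order.

For a real $L\times L$ matrix $M\succeq0$, define
\[
Y_M=MX+Z_M,\qquad \Phi(M)=\tfrac1nI(X;Y_M),
\]
where the columns of $Z_M$ are i.i.d.\ $\CN(0,M)$ and independent of everything
else. Observing $Y_M$ is equivalent to observing $M^{1/2}X$ in unit noise. In
particular, $Y_{cc^T}$ is equivalent to $c^TX+\z$. The posterior law of $X$ is
proportional to
\begin{equation}\label{eq:post}
\Pr(X=x)\exp\big(2\operatorname{Re}\tr(x^\dagger Y_M)-\tr(x^\dagger Mx)\big).
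\end{equation}
Thus, for independent noises, $Y_M+Y_{M'}$ is a version of $Y_{M+M'}$ and is a
sufficient statistic of the pair $(Y_M,Y_{M'})$. We use the following known result,
applied to the real and imaginary parts of $X$.

\begin{thm}[\cite{RPD18}; see also \cite{PV06,PP09}]\label{thm:immse}
For any finitely valued $X$, with or without independent rows, $\Phi$ is continuous,
nondecreasing and concave on $\{M\succeq0\}$. Its gradient is
$\mathsf E(M)=\langle X-\EE[X|Y_M]\rangle$.
\end{thm}

Call a real matrix $\Sigma$ {\em admissible} if $0\prec\Sigma\preceq\Pi$. With
$K=\Sigma^{-1}$ and $M=K-\Pi^{-1}$, set
\[
\Delta(\Sigma)=\log\frac{\det\Pi}{\det\Sigma}-\Phi(M),\qquad
J(\Sigma)=K-K\,\mathsf E(M)\,K.
\]
For Gaussian inputs of full power, $\Sigma$ would be the posterior covariance and
both quantities would vanish. We have $\Delta(\Pi)=0$, and $\nabla\Delta=-J$ by
Theorem~\ref{thm:immse}. Let $\Phi_\ell$, $\Delta_\ell$ and $J_\ell$ be the scalar
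functions defined in the same way from $X_\ell$ alone.

The next lemma uses the martingale familiar from F\"ollmer's drift and stochastic
localization \cite{Fol85,Eld13}.

\begin{lem}\label{lem:J}
The function $J$ is positive semidefinite and nonincreasing, and
\begin{equation}\label{eq:diag}
J(\Sigma)_{\ell\ell}\le J_\ell\big(1/(\Sigma^{-1})_{\ell\ell}\big).
\end{equation}
Consequently $\Delta\ge0$, and if $A\succeq0$ and both $\Sigma$ and $\Sigma+A$ are
admissible, then
\begin{equation}\label{eq:step}
0\le\tr\big(J(\Sigma+A)A\big)\le\Delta(\Sigma)-\Delta(\Sigma+A)\le\tr\big(J(\Sigma)A\big).
\end{equation}
\end{lem}

\begin{IEEEproof}
Let $\Xi_M=KX-Y_M=\Pi^{-1}X-Z_M$ and $\xi_M=\EE[\Xi_M|Y_M]$. Then
$\Xi_M-\xi_M=K(X-\EE[X|Y_M])$ and
$\langle\Xi_M\rangle=\Pi^{-1}\langle X\rangle\Pi^{-1}+M$. By orthogonality,
\[
J(\Sigma)=\langle\xi_M\rangle+\Pi^{-1}(\Pi-\langle X\rangle)\Pi^{-1}.
\]
The last term is a constant nonnegative diagonal matrix, so $J\succeq0$.

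Realize $Y_{M+M'}$ as $Y_M+Y_{M'}$. By sufficiency,
$\xi_{M+M'}=\EE[\Xi_M-Z_{M'}|Y_M,Y_{M'}]$, and hence $\EE[\xi_{M+M'}|Y_M]=\xi_M$. By
Jensen's inequality, $\langle\xi_M\rangle$ is nondecreasing in $M$. Therefore $J$ is
nonincreasing in $\Sigma$.

Row $\ell$ of $\Xi_M$ is $K_{\ell\ell}X_\ell-Y'$, where
$Y'=M_{\ell\ell}X_\ell+(Z_M)_\ell$ is a function of $(Y_M,X_{-\ell})$. By
\eqref{eq:post} and independence, the law of $X_\ell$ given $(Y_M,X_{-\ell})$ is its
law given $Y'$. So the conditional mean of this row given $(Y_M,X_{-\ell})$ is the
single-user version of $\xi$ with parameter $M_{\ell\ell}$. Jensen's inequality now
gives \eqref{eq:diag}. Integrating $\nabla\Delta=-J$ along a segment gives
\eqref{eq:step}.
\end{IEEEproof}

\subsection{An Information Inequality}

Let $V$ be any random variable jointly distributed with $X$. The noises $Z_M$ are
taken independent of $(X,V)$. Put
\[
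r_\ell=\tfrac1nI(X_\ell;V|X_{-\ell}),\qquad F(M)=\tfrac1nI(X;V|Y_M).
\]
Since $nF(M)=I(X;V)-I(Y_M;V)$, the function $F$ is nonincreasing.

\begin{lem}\label{lem:tilt}
Let $\lambda$ be a probability vector, let $M_1,\dots,M_L\succeq0$, and let
$N\succeq\sum_\ell\lambda_\ell M_\ell$. Then
\[
\sum_\ell\lambda_\ell r_\ell\le F(N)+\Phi(N)
-\sum_\ell\lambda_\ell\big[\Phi(M_\ell)-\Phi_\ell((M_\ell)_{\ell\ell})\big].
\]
\end{lem}

\begin{IEEEproof}
By the chain rule,
\[
nF(M)\ge I(X_\ell;V|X_{-\ell},Y_M)\ge nr_\ell-I(X_\ell;Y_M|X_{-\ell})
=nr_\ell-n\Phi_\ell(M_{\ell\ell}).
\]
Also, $n(F+\Phi)(M)=I(X;V)+I(X;Y_M|V)$. This is concave and nondecreasing in $M$, by
Theorem~\ref{thm:immse} applied to each conditional law of $X$ given $V$. Hence
$\sum_\ell\lambda_\ell(F+\Phi)(M_\ell)\le(F+\Phi)(N)$. The two inequalities give the
claim.
\end{IEEEproof}

We now choose the matrices so that all dependence on the input laws cancels.

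\begin{thm}\label{thm:ineq}
Let $c\in\RR^L$ and a probability vector $\lambda$ satisfy
\begin{equation}\label{eq:kkt}
(\Pi^{-1}+cc^T)\lambda=\one,
\end{equation}
and put $p=\min_\ell p_\ell$. Suppose that $p\ge29$, or that $L=2$,
$\lambda_1=\lambda_2$ and $p_1=p_2\ge15/2$. Then, for every $V$,
\[
\sum_\ell\lambda_\ell\,I(X_\ell;V|X_{-\ell})\le
I(X;V\,|\,c^TX+\z)+n\sum_\ell\lambda_\ell\log p_\ell,
\]
where $\z\sim\CN(0,I_n)$ is independent of $(X,V)$.
\end{thm}

\begin{IEEEproof}
Let $G=\sum_\ell\lambda_\ell(r_\ell-\log p_\ell)-F(cc^T)$. We must show that $G\le0$.
Write $\bar\Delta=\sum_\ell\lambda_\ell\Delta_\ell$ and $v_\ell=e_\ell-\lambda$. The
vectors $v_\ell$ are orthogonal to $\one$ and satisfy
\[
\|v_\ell\|^2\le2,\qquad \sum_\ell\lambda_\ell v_\ell=0,\qquad
\sum_\ell\lambda_\ell v_\ell v_\ell^T=\diag(\lambda)-\lambda\lambda^T.
\]

{\em Step 1: A family of bounds.}
Let $0\preceq B\preceq(p-1)I$ have kernel $\RR\one$ and pseudoinverse $B^+$, and let
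$b>0$. Call $(B,b)$ {\em feasible} if each $\Sigma_\ell=B+be_\ell e_\ell^T$ is
admissible and
\begin{equation}\label{eq:feas}
1/b+\sum_\ell\lambda_\ell v_\ell^TB^+v_\ell\le1.
\end{equation}
We claim that every feasible pair satisfies
\begin{equation}\label{eq:key}
G\le\sum_\ell\lambda_\ell\Delta(B+be_\ell e_\ell^T)-\Delta(B+\lambda\lambda^T)-\bar\Delta(b).
\end{equation}

The matrix $\Sigma_0=B+\lambda\lambda^T$ is admissible. Write $x\in\RR^L$ as
$\sigma\lambda+x'$ with $x'\perp\one$. Then also $x=\sigma e_\ell+(x'-\sigma v_\ell)$,
and
\begin{equation}\label{eq:forms}
x^T\Sigma_0^{-1}x=\sigma^2+x'^TB^+x',\qquad
x^T\Sigma_\ell^{-1}x=\sigma^2/b+(x'-\sigma v_\ell)^TB^+(x'-\sigma v_\ell).
\end{equation}
It follows that $\det\Sigma_\ell=b\det\Sigma_0$ and
$(\Sigma_\ell^{-1})_{\ell\ell}=1/b$. The cross terms cancel on averaging, so
\eqref{eq:feas} gives $\sum_\ell\lambda_\ell\Sigma_\ell^{-1}\preceq\Sigma_0^{-1}$.

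Next, let $K_0=\Pi^{-1}+cc^T$ and $\kappa=\lambda^T\Pi^{-1}\lambda\le1/p$. By
\eqref{eq:kkt},
\[
x^TK_0x=\sigma^2+x'^TK_0x',\qquad (c^T\lambda)^2=1-\kappa,\qquad
(c^Tx')(c^T\lambda)=-x'^T\Pi^{-1}\lambda.
\]
The Cauchy--Schwarz inequality then yields
\[
x'^TK_0x'\le\frac{x'^T\Pi^{-1}x'}{1-\kappa}\le\frac{\|x'\|^2}{p-1}\le x'^TB^+x'.
\]
Hence $K_0\preceq\Sigma_0^{-1}$.

Apply Lemma~\ref{lem:tilt} with $M_\ell=\Sigma_\ell^{-1}-\Pi^{-1}$ and
$N=\Sigma_0^{-1}-\Pi^{-1}\succeq cc^T$. We have $F(N)\le F(cc^T)$ and
\[
\Phi(N)-\Phi(M_\ell)=\log b+\Delta(\Sigma_\ell)-\Delta(\Sigma_0),\qquad
\Phi_\ell((M_\ell)_{\ell\ell})=\log(p_\ell/b)-\Delta_\ell(b).
\]
This proves \eqref{eq:key}.

{\em Step 2: The case $p\ge29$.}
Let $B_j=16Q-2v_jv_j^T$, so that $12Q\preceq B_j\preceq16Q$. The pairs $(16Q,2)$ and
$(B_j,12)$ are feasible. Since $\lambda=e_j-v_j$, we have
$\lambda\lambda^T\preceq2e_je_j^T+2v_jv_j^T$, that is,
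$B_j+\lambda\lambda^T\preceq16Q+2e_je_j^T$. As $\Delta$ is nonincreasing,
\eqref{eq:key} for $(16Q,2)$ gives
\[
G\le\sum_j\lambda_j\Delta(B_j+\lambda\lambda^T)-\Delta(16Q+\lambda\lambda^T)-\bar\Delta(2).
\]
Averaging \eqref{eq:key} over the pairs $(B_j,12)$ gives
\[
G\le\sum_{j,\ell}\lambda_j\lambda_\ell\Delta(B_j+12e_\ell e_\ell^T)
-\sum_j\lambda_j\Delta(B_j+\lambda\lambda^T).
\]
Adding the two, we obtain
\begin{equation}\label{eq:sum}
2G\le\sum_{j,\ell}\lambda_j\lambda_\ell
\big[\Delta(B_j+12e_\ell e_\ell^T)-\Delta(16Q+\lambda\lambda^T)\big]-\bar\Delta(2).
\end{equation}

Let $A_j=2v_jv_j^T+\lambda\lambda^T$ and $J^{(\ell)}=J(12Q+12e_\ell e_\ell^T)$. The
matrix
\[
B_j+12e_\ell e_\ell^T+A_j=16Q+\lambda\lambda^T+12e_\ell e_\ell^T
\]
lies between $16Q+\lambda\lambda^T$ and $29I$, and so is admissible. By
\eqref{eq:step} and the monotonicity of $\Delta$ and $J$, the bracket in
\eqref{eq:sum} is at most $\tr(J^{(\ell)}A_j)$. Furthermore,
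$\sum_j\lambda_jA_j\preceq2\diag(\lambda)$.

By \eqref{eq:forms}, the $i$th diagonal entry of $(12Q+12e_\ell e_\ell^T)^{-1}$ is
$(1+\|e_i-e_\ell\|^2)/12\le1/4$. Thus $J^{(\ell)}_{ii}\le J_i(4)$ by \eqref{eq:diag},
and
\[
2G\le\sum_i\lambda_i\big[2J_i(4)-\Delta_i(2)\big].
\]
The single-user case of \eqref{eq:step} gives
$2J_i(4)\le\Delta_i(2)-\Delta_i(4)\le\Delta_i(2)$. Hence $G\le0$.

{\em Step 3: Two symmetric users.}
Here $v_\ell v_\ell^T=Q/2$ and $p\ge15/2$. The pair $(\frac{5p}6Q,\frac p6)$ is
feasible, and
\[
\lambda\lambda^T\preceq\tfrac54e_\ell e_\ell^T+5v_\ell v_\ell^T
\preceq\tfrac p6e_\ell e_\ell^T+\tfrac p3Q.
\]
So \eqref{eq:key} gives
\begin{equation}\label{eq:two}
G\le\Delta(\tfrac p2Q+\lambda\lambda^T)-\bar\Delta(p/6).
\end{equation}
Now take the pair $(\frac p2Q,\frac{2p}3)$. Direct calculation gives
$\Sigma_1^{-1}-\Pi^{-1}=\frac5p\alpha\alpha^T$ with $\alpha=(1,3)^T/\sqrt{10}$, and
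the same for $\Sigma_2$ with the coordinates exchanged. In particular, this pair is
feasible too.

The entropy power inequality in Lieb's form \cite{Lie78} states that
$h(\alpha_1U_1+\alpha_2U_2)\ge\alpha_1^2h(U_1)+\alpha_2^2h(U_2)$ for independent
$U_1,U_2$ and a unit vector $\alpha$. Take $U_\ell=\sqrt{5/p}\,X_\ell+\z_\ell$, with
independent unit noises. This gives
$\Delta(\Sigma_1)\le\frac1{10}\Delta_1(p/6)+\frac9{10}\Delta_2(p/6)$, and
symmetrically for $\Sigma_2$. So \eqref{eq:key} gives
$G\le\bar\Delta(p/6)-\Delta(\frac p2Q+\lambda\lambda^T)$. Adding \eqref{eq:two} shows
that $G\le0$.
\end{IEEEproof}

\subsection{The Converse}

Let $t>0$ attain the minimum in \eqref{eq:D}, and put $m_\ell=(1-tg_\ell)_+$.
Stationarity gives $t=\sum_\ell g_\ell m_\ell$, and hence
$D=\sum_\ell m_\ell(tg_\ell+m_\ell)=\sum_\ell m_\ell$. Given a code, define
\[
\beta_\ell=\frac{m_\ell+tg_\ell}{\sqrt D},\quad p_\ell=\beta_\ell^2,\quad
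c_\ell=\frac{g_\ell}{\beta_\ell},\quad \lambda_\ell=\frac{m_\ell}D,\quad
X_\ell=\frac{h_\ell\x_\ell}{c_\ell}.
\]
Then $\y=c^TX+\z$ and $\EE\|X_\ell\|^2\le np_\ell$. Since
$m_\ell+tg_\ell=\max\{1,tg_\ell\}$, we have $p_\ell\ge1/D$, with equality whenever
$\lambda_\ell>0$. Therefore $\lambda_\ell/\beta_\ell=m_\ell/\sqrt D$ and
$c^T\lambda=t/\sqrt D$, which gives \eqref{eq:kkt}.

Evaluating \eqref{eq:D} at $1/g_{\min}$ shows that $1/D\ge g_{\min}^2$. For two
symmetric users, $1/D=g_1^2+1/2$. So Theorem~\ref{thm:ineq} applies under either
hypothesis of Theorem~\ref{thm:main}.

Take $V=\bu$. We have $H(\bu|X_{-\ell})=nR$ because $a_\ell\ne0$. Both $H(\bu|X)$ and
$I(X;\bu|\y)$ are at most $H(\bu|\y)$, which is $o(n)$ by Fano's inequality. Hence
\[
R\le\sum_\ell\lambda_\ell\log p_\ell+o(1)=\log(1/D)+o(1).
\]
Finally, a partition with annihilator $(\pi)$ satisfies
$\pi\Lambda\subseteq\Lambda'$. It has at most $q^{sn}$ cosets, so its rate is at most
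$s\log q$.

\subsection{Code Construction, Encoding and Decoding}

The following proposition completes the proof of Theorem~\ref{thm:main}. It uses the
encoder and decoder of \cite{NG11,FSK10} and Loeliger's averaging argument
\cite{Loe97}. The averaging is done at an auxiliary prime, so that the message field
stays fixed.

\begin{prop}\label{prop:ach}
At any SNR, and for every $\pi$ satisfying \eqref{eq:ann}, partitions with
annihilator $(\pi)$ achieve every rate $0<R<\min\{\log(1/D),\,s\log q\}$.
\end{prop}

\begin{IEEEproof}
Let $n$ be large and $k=\lceil nR/\log q\rceil$, so that $s\le k\le sn$. Fix $D'$
with $D<D'<e^{-R}$. Let $\mathcal B$ and $\mathcal B'$ be the centered balls in
$\CC^n$ of radii $\sqrt n$ and $\sqrt{nD'}$.

{\em Code construction.}
By the Chinese remainder theorem,
$\OO^n/\pi\OO^n\cong\bigoplus_i(\OO/(\pi_i))^n\cong\FF_q^{sn}$. Keep $k$ of these
coordinates, including at least one for each $i$. This defines a surjection
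$\varphi:\OO^n\to\FF_q^k$. Let $\tau\nmid\pi$ be a prime of $\OO$ with large index
$q'$, and let $\psi$ be a uniformly random nonzero linear form on $(\OO/(\tau))^n$.
Set
\[
\Lambda=\gamma\{\nu\in\OO^n:\psi(\nu)=0\},\qquad
\Lambda'=\Lambda\cap\gamma\ker\varphi.
\]
Since $\gamma\tau\OO^n\subseteq\Lambda$, the label $\varphi(\nu/\gamma)$ identifies
$\Lambda/\Lambda'$ with $\FF_q^k$, and the annihilator is $(\pi)$. Choose $\gamma>0$
so that the covolume of $\Lambda'$ is $\vol(\Lambda')=\vol(\mathcal B)/n$.

Let $q'\to\infty$ with $n$ fixed. Then $\gamma\to0$ and $\gamma|\tau|\to\infty$.
Each point outside $\tau\OO^n$ is annihilated by $\psi$ with probability
$(1+o(1))/q'$. By convergence of Riemann sums, for $\Gamma\in\{\Lambda,\Lambda'\}$
and every continuous $f$ of compact support,
\begin{equation}\label{eq:MH}
\EE\sum_{\nu\in\Gamma\setminus\{0\}}f(\nu)\longrightarrow\frac1{\vol(\Gamma)}\int f.
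\end{equation}

{\em Encoding.}
Let the dithers $\boldsymbol d_\ell$ be independent and uniform modulo $\Lambda'$.
User $\ell$ shifts the coset labeled $a_\ell\w_\ell$ by $\boldsymbol d_\ell$ and
takes its shortest vector $\bar\x_\ell$. If $\bar\x_\ell\notin\mathcal B$, it sends
zero and we count an error. Otherwise it sends
\[
\x_\ell=h_\ell^{-1}\min\{g_\ell,1/t\}\,\bar\x_\ell,
\]
which meets the power constraint. The number $S$ of points of the shifted coset in
$\mathcal B$ has mean $n$. By \eqref{eq:MH},
\[
\EE[S(S-1)]=\EE\sum_{\nu\in\Lambda'\setminus\{0\}}
\frac{\vol(\mathcal B\cap(\mathcal B+\nu))}{\vol(\Lambda')}\longrightarrow n^2.
\]
Chebyshev's inequality gives $\Pr(S=0)\le2/n$ for large $q'$.

{\em Decoding.}
If no encoder fails, then $t\y-\sum_\ell\boldsymbol d_\ell$ is a point of $\Lambda$
with label $\bu$, plus the noise $\bn=t\z-\sum_\ell m_\ell\bar\x_\ell$. The receiver
outputs the label of the nearest point of $\Lambda$. It errs only if
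$\bn\notin\mathcal B'$, or if $\bn\in\mathcal B'\cap(\mathcal B'+\nu)$ for some
nonzero $\nu\in\Lambda$.

Given the lattices, the $\bar\x_\ell$ are independent, with densities at most
$1/\vol(\Lambda')$. On $\mathcal B$ this is at most $en^{3/2}$ times the $\CN(0,I_n)$
density, by Stirling's bound. At the cost of a factor $(en^{3/2})^L$, we may
therefore take $\bn\sim\CN(0,DI_n)$, independent of the lattices. The first error
event then has exponentially small probability. By \eqref{eq:MH}, for large $q'$ the
second has probability at most
\[
2\vol(\mathcal B')/\vol(\Lambda)=2nq^k(D')^n,
\]
which is also exponentially small. So some fixed choice of lattices and dithers has
vanishing error probability.
\end{IEEEproof}

\section{Applications of the Inequality}

\subsection{Zhu--Gastpar Revisited}

Suppose that the users have different rates $R_\ell$, and that the receiver may
decode any function from which each message can be recovered given the others. Let
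$g=(g_1,\dots,g_L)^T$. By decoding a sum of lattice points, the scheme of
\cite[Thm.~1]{ZG17} achieves $R_\ell=(\log\beta_\ell^2)_+$ for any positive vector
$\beta$ with $\beta^T(I+gg^T)^{-1}\beta=1$.

If $g_{\min}^2\ge30$, this scheme maximizes every positively weighted sum of rates.
To see this, fix a positive probability vector $\lambda$, and let $\beta$ maximize
$\sum_\ell\lambda_\ell\log\beta_\ell^2$. With $\mu_\ell=\lambda_\ell/\beta_\ell$, the
Lagrange condition is $\beta=\mu+(g^T\mu)g$. This is \eqref{eq:kkt} for
$p_\ell=\beta_\ell^2$ and $c_\ell=g_\ell/\beta_\ell$. Moreover,
\[
1=\|\mu\|^2+(g^T\mu)^2\le(1+g_{\min}^{-2})(g^T\mu)^2,
\]
so $p_\ell\ge g_{\min}^4/(1+g_{\min}^2)>29$. Taking $V$ to be the decoded function,
Theorem~\ref{thm:ineq} and Fano's inequality show that all achievable rates satisfy
$\sum_\ell\lambda_\ell R_\ell\le\sum_\ell\lambda_\ell\log\beta_\ell^2$.

\subsection{The Two-Way Relay Channel}

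We use the two-phase model of \cite{WNPS10}. Two users with independent messages of
rate $R$ transmit with power $P$, and a relay receives $\y=\x_1+\x_2+\z\in\CC^n$. The
relay then broadcasts an arbitrary function of $\y$, of length $n$ and power $P$.
Each user receives it in unit Gaussian noise and must decode the other's message. The
supremum $\Cex$ of the achievable rates is the {\em exchange capacity}. It is known
that $\log(1/2+P)\le\Cex\le\log(1+P)$ \cite{WNPS10}.

\begin{thm}\label{thm:twrc}
For every $P>0$ we have $\Cex<\log(1+P)$. For $P>7$,
\[
0\le\Cex-\log(\tfrac12+P)\le\frac7P\log\frac{1+P}{\frac12+P}<\frac7{2P^2}.
\]
\end{thm}

\begin{IEEEproof}
Take $X_\ell=\x_\ell$ and $\Pi=PI$. The two downlink outputs have the same
conditional law given $\y$; let $V$ be either of them. By Fano's inequality and the
capacity of the downlink,
\[
r_\ell\ge R-o(1),\qquad
\eta\triangleq\tfrac1nI(\y;V|X)=\tfrac1n[I(\y;V)-I(X;V)]\le\log(1+P)-R+o(1).
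\]

Now $V$ depends on $\z$, so we first pass to independent noise. We use a coupling in
the spirit of \cite{PW16,AC23}. Talagrand's inequality \cite{Tal96} states that the
squared quadratic Wasserstein distance from any law to $\CN(0,I_n)$ is at most its
relative entropy with respect to $\CN(0,I_n)$. Apply it to the law of $\z$ given
$(X,V)$. We obtain $\z^*\sim\CN(0,I_n)$, independent of $(X,V)$, with
\[
\EE\|\z-\z^*\|^2\le I(\z;X,V)=n\eta.
\]
For $0<\theta<1$, let $\y'=\x_1+\x_2+\z^*+\z'$, where
$\z'\sim\CN(0,(\theta^{-1}-1)I_n)$ is independent of everything else. Then $\y'$ is
equivalent to $Y_{\theta\one\one^T}$. By the Gaussian maximum entropy bound,
\[
I(X;\y'|\y,V)\le h(\y'-\y)-h(\z')\le\frac{\theta}{1-\theta}\,n\eta.
\]
Since $I(X;V,\y)=I(X;\y)$, the chain rule gives
\[
I(X;V|\y')\le I(X;\y)-I(X;\y')+I(X;\y'|\y,V).
\]
By the monotonicity of $\Delta$, the difference of the first two terms is at most its
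Gaussian value. Thus
\begin{equation}\label{eq:shift}
F(\theta\one\one^T)\le\log\frac{1+2P}{1+2\theta P}+\frac{\theta}{1-\theta}\,\eta.
\end{equation}

For $P>7$, take $\theta=7/P$. After rescaling the inputs to power $15/2$,
Theorem~\ref{thm:ineq} with $c=\sqrt{14/15}\,\one$ gives
$(r_1+r_2)/2\le F(\theta\one\one^T)+\log(15/2)$. Hence
\[
R\le\log(\tfrac12+P)+\frac{\theta}{1-\theta}\big(\log(1+P)-R\big),
\]
which rearranges to the stated upper bound.

For the first claim, suppose that $R=\log(1+P)$ is achievable. Then $\eta\to0$. Also
$\Delta_\ell(P/(1+P))\to0$, because $\Phi_\ell(1)\ge r_\ell$. By \eqref{eq:step},
$J_\ell(b)\to0$ whenever $P/(1+P)<b\le P$. Fix $M\succeq0$ with diagonal entries
below $1$, and let $\Sigma=(M+\Pi^{-1})^{-1}$. Then $J(\Sigma)\to0$ by
\eqref{eq:diag}, so $\Delta(\Sigma)\le\tr(J(\Sigma)(\Pi-\Sigma))\to0$. That is,
$\Phi(M)\to\log\det(I+PM)$.

Let $\epsilon>0$ be small, $\theta<(1+\epsilon)^{-2}$ and
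$\alpha=(1-\epsilon,1+\epsilon)^T$. Apply Lemma~\ref{lem:tilt} with equal weights to
$M_1=\theta\alpha\alpha^T$, the matrix $M_2$ obtained by exchanging the users, and
their average $N=\theta(\one\one^T+2\epsilon^2Q)$. Bound $F(N)$ by \eqref{eq:shift}.
Letting $n\to\infty$ and then $\theta\uparrow(1+\epsilon)^{-2}$, we get
\[
\log(1+P)\le\log(1+2P)+\log(1+2\epsilon^2P)
-\log\Big(1+\frac{P}{1+P(1-\epsilon)^2/(1+\epsilon)^2}\Big).
\]
The two sides agree at $\epsilon=0$, where the right side has a negative derivative.
This is a contradiction.
\end{IEEEproof}

A relay can forward a decoded sum. So for $h_1=h_2=1$ we also have
$C\le\Cex<\log(1+P)$ at every SNR.

\section{The Low-SNR Regime}

Let $L=2$ and $h_1=h_2=1$. Decoding both messages achieves $\frac12\log(1+2P)$.
Wilson {\em et al.} \cite{WNPS10} proposed time sharing between this scheme and
lattice decoding. The two rate curves have a common tangent, which touches them at
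$P=(e-1)/2$ and $P=e-1/2$. So the threshold $7$ in Theorem~\ref{thm:main} cannot be
lowered below $e-1/2$.

One might hope that the concave envelope of the two curves is the capacity at every
SNR. This is false. We use a sparse superposition code \cite{JB12} shared by both
users, as in unsourced random access \cite{Pol17}. The receiver then need not learn
which user sent which vector.

\begin{prop}
For every $P>0$ and every sufficiently large prime $q$, we have
$C_q>\frac12\log(1+2P)$. Hence $C$ strictly exceeds the time-sharing envelope for all
$0<P<e-1/2$.
\end{prop}

\begin{IEEEproof}
We may assume $a_1=a_2=1$. Put
\[
c_0=\log(1+2P),\qquad m=\lceil\log^3q\rceil,\qquad
n=\big\lceil(2m\log q-\tfrac m2\log2)/c_0\big\rceil.
\]
Asymptotics refer to $q\to\infty$ with $P$ fixed. Draw independent vectors
$\bff_{i,w}\sim\CN(0,\frac PmI_n)$ for $1\le i\le m$ and $w\in\FF_q$. For a set $T$ of
indices, let $\bff_T$ be the corresponding sum. Each user encodes a uniform
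$\w\in\FF_q^m$ as $\sum_i\bff_{i,w_i}$.

Call a set with exactly two indices for each $i$ a {\em pattern}. Except with
probability at most $m/q$, the two messages differ in every coordinate. In that case
$\y=\bff_A+\z$ for a pattern $A$ that determines $\w_1+\w_2$. The number of patterns
$A'$ with $|A'\setminus A|=j$ is at most $N_j=\binom{2m}jq^j2^{-(j-m)_+}$. Let
$\phi_v$ be the $\CN(0,vI_n)$ density. The receiver looks for a unique pattern $A'$
such that
\[
\frac{\phi_1(\y-\bff_{A'})}{\phi_{1+|T|P/m}(\y-\bff_{A'\setminus T})}\ge m^2N_{|T|}
\qquad\text{for all nonempty }T\subseteq A'.
\]
For $A'\ne A$ and $T=A'\setminus A$, the ratio has mean $1$. By Markov's inequality,
the probability that some wrong pattern passes is at most $2/m$.

For $A'=A$ and $|T|=j$, the logarithm of the ratio is
$n\log(1+jP/m)+\zeta_T-\zeta_\emptyset$, where $\zeta_T=\|\z+\bff_T\|^2/(1+jP/m)$. Put
$j^*=\min\{j,2m-j\}$. By strict concavity, $\log(1+jP/m)$ exceeds $jc_0/(2m)$ by at
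least a positive constant times $j^*/m$. Also $\binom{2m}j\le(2m)^{j^*}$. So for some
$\delta>0$, all large $q$ and $1\le j\le2m$,
\[
n\log(1+jP/m)-\log(m^2N_j)\ge
\begin{cases}\delta j^*\log q,&j\le m,\\ \delta j^*\log q+m/4,&j>m.\end{cases}
\]

Let $T'=\emptyset$ if $j\le m$, and $T'=A$ otherwise. Then $\zeta_T$ and $\zeta_{T'}$
are squared norms of standard Gaussian vectors whose correlation $\rho$ satisfies
$1-\rho^2\le j^*P/m$. For $0<\theta\le1/2$,
\[
\EE e^{\theta(\zeta_{T'}-\zeta_T)}=\big(1-\theta^2(1-\rho^2)\big)^{-n}
\le e^{2\theta^2Pj^*n/m}.
\]
Since $n/m=O(\log q)$, a small fixed $\theta$ gives
$\Pr(\zeta_{T'}-\zeta_T>\delta j^*\log q)\le q^{-\delta'j^*}$ for some $\delta'>0$.
The sum of these bounds over all $T\ne\emptyset,A$ is $O(mq^{-\delta'})$. By
Chebyshev's inequality, $\Pr(\zeta_\emptyset-\zeta_A>m/4)=O(n/m^2)$. The total error
probability is therefore $O(\log^{-2}q)$.

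Now fix $q$ and use this scheme repeatedly. In each use, draw fresh vectors
$\bff_{i,w}$ and add to the inputs fresh uniform offsets known to the receiver. The
receiver obtains $\w_1+\w_2$ plus i.i.d.\ errors that are independent of the inputs.
Each error has entropy $o(m)$ by Fano's inequality. A common linear outer code for
this additive channel achieves the rate
\[
\frac{m\log q-o(m)}n\ge\frac{c_0}2+\frac{(m/4)\log2-o(m)}n>\frac{c_0}2.
\]
By the law of large numbers, any power limit above $P$ is met with probability tending
to one. We count a violation as an error, send zero instead, and fix the randomness.
Time sharing makes $C_q$ concave, and hence continuous, in $P$. This proves the first
claim.

If $q\equiv1\pmod4$, then $\ZZ[i]$ has a prime of index $q$. By
Proposition~\ref{prop:ach}, the lattice rate at $P=e-1/2$ is then achievable over
$\FF_q$. Time sharing with the above scheme at $P=(e-1)/2$ beats the envelope on its
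linear part.
\end{IEEEproof}

\section{Conclusion}

We have shown that the lattice partitions of \cite{FSK10} achieve the computation
capacity of the Gaussian multiple-access channel once every received SNR exceeds an
absolute constant. In particular, the term $1/2$ in $\log(1/2+P)$ belongs to the
computation problem and is not a defect of lattice codes. For two-phase two-way
relaying, the same rate is optimal up to $O(P^{-2})$.

The capacity at low SNR remains open. So does the exact threshold for two symmetric
users, which lies between $e-1/2$ and $7$. When the gains are unequal and unknown to
the transmitters, Theorem~\ref{thm:main} gives only an upper bound.

\end{document}
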